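\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\IZ}{\mathbb Z}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\caln}{\mathcal N}
\newcommand{\calc}{\mathcal C}
\newcommand{\calt}{\mathcal T}
\newcommand{\calz}{\mathcal Z}
\newcommand{\bfT}{\mathbf T}
\newcommand{\bfX}{\mathbf X}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\edub}[1]{\underline{\underline{E}}#1}

\begin{document}

\title{A counterexample to the conjecture of\\ Juan-Pineda and Leary}
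\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a torsionfree group which is not virtually cyclic and whose
classifying space for the family of virtually cyclic subgroups has a finite
two-dimensional model. This disproves a conjecture of Juan-Pineda and Leary.
The group is an ascending HNN-extension. It is obtained by applying to itself
a Higman embedding which preserves asphericity and creates no subgroup $\IZ^2$.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $\edub{G}$ be the classifying space of a group $G$ for the family of virtually
cyclic subgroups. Its equivariant homology is the source of the assembly map in the
Farrell-Jones conjecture, so one wants to know how small a model for it can be.
L\"uck-Weiermann~\cite{LW} gave a general construction of models and determined
their minimal dimension for many groups. They set aside the question whether a
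model can be \emph{finite}, i.e., have only finitely many orbits of cells.
Juan-Pineda-Leary~\cite[Conjecture~1]{JL} had conjectured that this happens only in
the trivial case where $G$ is virtually cyclic. We show that the conjecture is false.

\begin{theorem}\label{the:main}
There exists a group $G$ with the following properties:
\begin{enumerate}
\item There is a finite two-dimensional model for $BG$;
\item There are finitely many elements of $G$ such that every element is conjugate
to a power of one of them;
\item The commensurator of an infinite cyclic subgroup is infinite cyclic or
isomorphic to the Baumslag-Solitar group $BS(1,5)$, and both cases occur.
In particular, $G$ is not virtually cyclic;
\item There is a finite two-dimensional $G$-$CW$-model for $\edub{G}$, and its
orbit space is not contractible.
\end{enumerate}
\end{theorem}

Two further questions get a negative answer. The first, going back
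to~\cite[Remark~17]{JL}, asks whether $G\backslash\edub{G}$ must be contractible if
it has the homotopy type of a finite complex. The second, due to
L\"uck-Reich-Rognes-Varisco, asks whether only finite, cyclic and dihedral groups
have a model of finite type for the family of cyclic subgroups. Both are discussed
in~\cite{PW3}.

The conjecture holds for hyperbolic groups~\cite{JL}, elementary amenable
groups~\cite{KMN}, acylindrically hyperbolic, one-relator and CAT(0) cube
groups~\cite{PW1}, linear groups~\cite{PW2}, Artin groups~\cite{PW3} and residually
finite groups~\cite{BCEL}. Almost all of these results use only the finiteness of the
$0$-skeleton, which for torsionfree groups is property~(ii). In the other direction,
Osin~\cite{Osin} constructed finitely generated torsionfree groups with two conjugacy
classes, and Fournier-Facio-Sun~\cite{FS} obtained such groups in every dimension
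$\ge2$. Groups of this kind never have a finite model
(see Remark~\ref{rem:two_classes}). Besides making elements conjugate with finitely
many relations, one has to keep the presentation aspherical and the commensurators
small. In practice this means that no conjugacy may be imposed twice.

Section~\ref{sec:criterion} contains the criterion which we will verify.
In Sections~\ref{sec:affine}--\ref{sec:filling}, we construct a Higman embedding.
Embeddings which preserve asphericity are due to Sapir~\cite{Sapir}, and malnormal
ones to Wagner~\cite{Wagner}. They rely on commutation relations, which we have to
avoid. Our substitute is an identity
$\alpha_0^n\alpha_1^{-n}\alpha_3^n\alpha_2^{-n}=1$, $n\in\IZ$, between generators of
four malnormal cyclic subgroups of $BS(1,5)$. In Section~\ref{sec:affine}, we encode a
recursive presentation in a square complex whose cells are numbered by integers,
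storing counters as exponents of primes as in Conway~\cite{Conway}. In
Section~\ref{sec:BS}, the identity above is used to place this infinite complex in a
finite complex of groups. Section~\ref{sec:filling} treats the resulting Dehn fillings.
Its methods are adapted from Wise's cubical small cancellation theory~\cite{Wise},
from the projection axioms of~\cite{BBF}, and from the shortening and bending
arguments of~\cite{CM,DGO,DHS}. Since our complexes are neither hyperbolic nor locally
finite and we need computable bounds, we give the proofs.

In Section~\ref{sec:self}, Kleene's recursion theorem is used to produce a group $V$
with an injective endomorphism $\phi$, and in Section~\ref{sec:proof} we show that
$G=\langle V,t\mid tvt^{-1}=\phi(v)\rangle$ has the desired properties. Ascending
HNN-extensions have been used to obtain finite presentations by
Baumslag-Dyer-Miller~\cite{BDM} and Olshanskii-Sapir~\cite{OS}; see also~\cite{FZ}.
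They allow us to impose conjugacies between elements of $V$ on the copy $\phi(V)$.
The elements $t^ku$ with $k\neq0$ are harder, since they correspond to twisted conjugacy
classes (see~\cite[Section~1]{PW1}). We conjugate $t^ku$ to $t^k$ by a word $x$ which the
embedding evaluates to $\phi^k(xu^{-1})$, so that $x$ reproduces its own spelling. The
main estimate, Proposition~\ref{prop:depth}, shows that $\phi^{-1}$ is contracting in
spite of these words. This lets us decide which conjugacies are still missing.

Our group maps onto $\IZ$ and contains $BS(1,5)$, and the proof needs both features.
This leaves the following question:
\begin{quote}\em
Is there a non-cyclic torsionfree group with a finite model for $\edub{G}$ which is
simple, or in which all centralizers of non-trivial elements are cyclic?
\end{quote}

\section{A criterion for the existence of a finite model}\label{sec:criterion}

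A $G$-$CW$-complex is a model for $\edub{G}$ if the fixed point sets of virtually
cyclic subgroups are contractible and all other fixed point sets are empty. Let $G$
be torsionfree. Two infinite cyclic subgroups are \emph{commensurable} if they
intersect non-trivially. The \emph{commensurator} $N_G[C]$ is the stabilizer of the
commensurability class of $C$ under conjugation. Let $E_C$ be a classifying space of
$N_G[C]$ for the family consisting of the trivial group and the cyclic groups
commensurable with $C$. By~\cite[Theorem~2.3]{LW}, a cellular $G$-pushout
\begin{equation}\label{eq:pushout}
\vcenter{\xymatrix{\coprod_C G\times_{N_G[C]}EN_G[C]\ar[r]^-i\ar[d]&EG\ar[d]\\
\coprod_C G\times_{N_G[C]}E_C\ar[r]&\edub{G}}}
\end{equation}
defines a model for $\edub{G}$, if $C$ runs through representatives of the
commensurability classes up to conjugacy, $i$ is an inclusion, and the left map is
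induced by $N_G[C]$-maps.

\begin{proposition}\label{prop:criterion}
Let $D$ be a finite aspherical $2$-complex with fundamental group $G$. Suppose that
there are finitely many representatives $C$, and that $r$ of them have an infinite
cyclic commensurator. Suppose that for each of the others, $N_G[C]$ is
$BS(1,5)=\langle b,\alpha\mid\alpha b\alpha^{-1}=b^5\rangle$ with $C=\langle b\rangle$,
and that these groups are carried by disjoint copies of their presentation complexes
in $D$. Then $\edub{G}$ has a finite two-dimensional model whose orbit space has
Euler characteristic $\chi(D)+r$.
\end{proposition}
\begin{proof}
After attaching $r$ annuli along one boundary circle each, the cyclic commensurators
are carried by circles disjoint from each other and from the other subcomplexes.
This gives the inclusion $i$. For $E_C$ take a point in the cyclic case and the
Bass-Serre tree otherwise. On orbit spaces, \eqref{eq:pushout} replaces $r$ circles by
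points and some complexes of Euler characteristic zero by circles.
\end{proof}

\begin{remark}\label{rem:two_classes}
If a torsionfree group has a finite model, then every $N_G[C]$ is finitely generated.
Indeed, it acts cocompactly and with cyclic stabilizers on the union of the fixed
point sets of the groups commensurable with $C$, and this union is connected. On the
other hand, if a generator of $C$ is conjugate to all its positive powers, then
$N_G[C]$ maps onto the multiplicative group $\IQ_{>0}$.
\end{remark}

\section{Encoding a presentation in an affine complex}\label{sec:affine}

\begin{definition}[Affine complex]
Let $K$ be a finite combinatorial $2$-complex. An \emph{affine complex} over $K$ is a
combinatorial map $Y\to K$ together with a numbering by $\IZ$ of the cells over each
cell of $K$, such that every side of a $2$-cell and every end of an edge of $K$ induces
a map $\IZ\to\IZ$ of the form $n\mapsto cn+r$ with $c\ge1$.
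\end{definition}

Fix a program which prints a finite or infinite sequence of non-empty relators in
generators $a_1,a_2,\ldots$ Everything called \emph{computable} below is computable
uniformly in this program. Let $T$ be the presentation complex, triangulated as
follows. Its rose has a \emph{petal} $a_m$ consisting of $m$ edges. A relator running
through $l$ edges is filled by a cylinder of $l\times l$ squares, each cut into two
triangles, with a cone on top. A path through the cone point is longer than the relator,
and all other paths can be projected to the rose. Hence a based loop of length $\ell$
in $T$ is homotopic to a word
\begin{equation}\label{eq:petals}
a_{m_1}^{\pm1}\cdots a_{m_r}^{\pm1}\quad\text{with}\quad m_1+\cdots+m_r\le\ell,
\end{equation}
and the same holds for free loops. A square complex is \emph{VH} if its edges are
divided into two classes which alternate around each square.

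\begin{proposition}\label{prop:affine}
One can compute a finite non-positively curved VH complex $K$ with embedded squares,
a connected based affine complex $Y\to K$, and a complex $Y^+$ obtained from $Y$ by
attaching finitely many discs, such that:
\begin{enumerate}
\item $Y\to K$ is a local isometry, and essential loops in $Y$ have length at least $10^4$;
\item There is a homotopy equivalence $\mu\colon Y^+\to\bfT/\bfT^{(0)}$, where $\bfT$ is
a computable disjoint union of copies of $T$, of triangles and of edges. It sends edges to
computable edge paths whose lengths have a computable common bound. Every edge of
$\bfT$ is represented by a computable loop in $Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
Number the edges and the triangles of $T$, including in the number of each cell of a
relator the computation which prints that relator. Let all unused natural numbers
stand for additional isolated triangles and edges. With suitable orientations, the
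$n$-th triangle reads $e_{f_1(n)}e_{f_2(n)}=e_{f_3(n)}$ for primitive recursive functions
$f_1,f_2,f_3$. Such functions are computed by nested bounded loops~\cite{MR}. So there
is a deterministic counter machine which halts from \emph{every} configuration, has
one halting state, and transforms the counters $(n,0,\ldots,0)$ into
$(f_i(n),0,\ldots,0)$ when started in the state $q_i$, for distinct states $q_1,q_2,q_3$.
Index the counters by odd primes $p_1,\ldots,p_k$, and let an odd integer $z$ store its
$p$-adic valuation in the counter $p$. Then the machine acts on pairs $(q,z)$.

Let $Z$ have the odd integers as vertices, edges $s(z)$ from $z$ to $z+2$, edges $d_p(z)$
from $z$ to $pz$, and a loop $e_q(z)$ at $z$ for each state $q$. Its $2$-cells are
\begin{itemize}
\item $s(z)\,d_p(z+2)=d_p(z)\,s(pz)\,s(pz+2)\cdots s(pz+2p-2)$;
\item $e_q(z)\,d=d\,e_{q'}(z')$ for each step $(q,z)\to(q',z')$, where $d$ is $d_p(z)$,
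$d_p(z')^{-1}$ or empty according as $z'$ is $pz$, $z/p$ or $z$;
\item $e_{q_1}(z)\,e_{q_2}(z)=e_{q_3}(z)$ for $z$ prime to $p_2\cdots p_k$.
\end{itemize}
Sorting the $2$-cells by residue classes of $z$ makes $Z$ affine over a finite complex
$K_0$ whose attaching maps are immersions. For each $p$ attach a disc along $d_p(1)$ and
the $s$-path from $1$ to $p$, and call the result $Z^+$. These discs and the cells of the
first kind form a contractible subcomplex which contains all vertices. Collapse it.
The steps of the machine form a forest with one halting configuration in each component,
so the cells of the second kind can be collapsed too. What remains is a one-vertex
complex as in~(ii), with one copy of $T$ for each odd integer prime to $p_1\cdots p_k$.

Now replace each $2$-cell of $K_0$, with boundary circle $C$, by an annulus
$C\times[0,1]$ and a torus $C\times S^1$ glued along $C\times\{1\}$. In $Z$, replace the
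$2$-cells over it by annuli and one cylinder $C\times\IR$, gluing the $n$-th annulus to
$C\times\{n\}$. Subdivide all squares into $10^4\times10^4$ squares, numbering each new
cell like the smallest old cell containing it. This defines $Y\to K$. The complex $K$ is
a graph of graphs with immersed attaching maps, hence VH and non-positively curved. The map
$Y\to K$ is locally injective. At each corner of a square, the edge transverse to the circles $C$
has the same number as the square, so the links of $Y$ are full in those of $K$.
This and the subdivision give~(i).

To get $Y^+$, attach the discs used for $Z^+$ and a disc along each $C\times\{0\}$.
Each cylinder together with its disc is contractible. Collapsing these gives $Z^+$ with
the centres of the cells over each $2$-cell of $K_0$ identified. Up to homotopy we may
instead join one vertex of each of these cells to a common new vertex. After
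contracting one new edge at each new vertex, the others become further isolated edges of
$\bfT$. All these maps are explicit, and they send edges to paths of bounded length.
\end{proof}

\section{A complex of Baumslag-Solitar groups}\label{sec:BS}

Put $\Lambda=\IZ[1/5]$. Let $B\cong BS(1,5)$ be the group of maps $x\mapsto5^kx+4r$ with
$k\in\IZ$, $r\in\Lambda$. Its orbits in $\Lambda$ are the four residue classes modulo $4$.
The stabilizer of $q\in\{0,1,2,3\}$ is generated by $\alpha_q(x)=5(x-q)+q$. Since
$\alpha_q^n\alpha_{q'}^{-n}$ is the translation by $(5^n-1)(q'-q)$, we have
\begin{equation}\label{eq:identity}
\alpha_0^n\alpha_1^{-n}\alpha_3^n\alpha_2^{-n}=1\qquad\text{for all }n\in\IZ.
\end{equation}
Make $\Lambda$ into a bipartite graph whose edges are the $B$-translates of the edges of the
cycle $(0,1,3,2)$. The action on edges is free.

\begin{lemma}\label{lem:link}
The embedded $4$-cycles in $\Lambda$ are the parallelograms
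$(x,\,x+5^k,\,x+5^k+2\cdot5^l,\,x+2\cdot5^l)$ with $x\in4\Lambda$. In particular, two
vertices have at most two common neighbours.
\end{lemma}
\begin{proof}
A step along an edge is $\pm5^k$ or $\pm2\cdot5^l$, and along a path the steps of each
kind alternate in sign. If all four steps are of one kind, then $5^a-5^b+5^c-5^d=0$, so
$a\in\{b,d\}$ and the path backtracks. Otherwise $5^a-5^b=\pm2(5^c-5^d)$. The equation
$5^i-1=2(5^j-1)$ with $i,j\ge1$ fails modulo $5$, so $a=b$ and $c=d$. As the path does
not backtrack, the two kinds alternate.
\end{proof}

Cut each square of $K$ into four. We call the old vertices \emph{free} and the new ones
\emph{midpoints} and \emph{centres}. Define a complex of groups as follows. The midpoint
of an oriented edge $e$ carries an infinite cyclic group $\langle\gamma_e\rangle$, and each centre carries
$B$. Label the sides of each old square cyclically by $0,1,3,2$. If side $q$ is attached to $e$
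by $n\mapsto cn+r$, then the edge from its midpoint to the centre carries an infinite
cyclic group, which identifies $\gamma_e^c$ with $\alpha_q^{\pm1}$. All other groups are trivial.
The small squares are attached along their boundaries, with $\gamma_e^r$ inserted
in the one at the terminal end of side $q$. Send the edge $(e,n)$ of $Y$ to the path along $e$
with $\gamma_e^n$ inserted at the midpoint. We choose the signs so that the
boundary of the $n$-th square over an old square is sent to the relation~\eqref{eq:identity}.

Replacing the groups by circles and presentation complexes gives a finite $2$-complex $\bfX$
with a map $Y\to\bfX$. Put $\Gamma=\pi_1(\bfX)$ and $P=\pi_1(Y)$.

In the local development, the link of a free vertex is its link in $K$, and the link of a
centre is $\Lambda$. The link of a midpoint has two copies of $\IZ$ as vertices, one for each
end of $e$, and a copy of $\IZ/c$ for each adjacent old square. Here $i$ in the first copy is joined to
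$i\bmod c$, and $j$ in the second to $j-r\bmod c$. All links have girth at least $4$. So the complex
of groups is developable~\cite[III.$\mathcal C$.4.17]{BH}, its development $X$ is a CAT(0) VH
complex, and $\bfX$ is aspherical. Let $o$ be the free base vertex. A path
midpoint--centre--midpoint has trivial stabilizer, since an affine map with two fixed points is
trivial. Hence so does every geodesic of length $3$.

We use the combinatorial metric and standard facts about CAT(0) cube complexes
(see~\cite{CFI,Wise}). The \emph{gate map} $\pi_W$ is the nearest point projection to a convex
subcomplex $W$. For convex $W,W'$ at distance $d$, the subcomplex $\pi_W(W')$ is crossed by exactly the
hyperplanes which cross both, and $W$ and $W'$ are joined by a \emph{bridge} $\pi_W(W')\times[0,d]$.
Intervals are finite. The vertices of $X$ embed isometrically and equivariantly in the product of the
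two trees dual to the two classes of hyperplanes. In particular, for $g\in\Gamma$ the median of
$g^{-1}o,o,go$ is fixed by $g$ or lies on an \emph{axis}, an invariant geodesic line which $g$
translates by its minimal displacement $\|g\|$.

\begin{lemma}\label{lem:sheets}
The subdivided universal covering $\widetilde Y$ embeds in $X$ as a convex subcomplex with stabilizer $P$.
Its translates $Y_i$ will be called \emph{sheets}. We have:
\begin{enumerate}
\item Distinct sheets meet in a set of diameter at most $4$;
\item The gate image in $Y_i$ of a halfspace disjoint from $Y_i$ has diameter at most $2$;
\item If a flat strip of length $l$ has a longitudinal line through centres in its interior, then at
least $l-2$ of its transverse hyperplanes cross a single sheet. This applies to all flat strips of width $3$.
\end{enumerate}
\end{lemma}
\begin{proof}
At free vertices, $\widetilde Y\to X$ is a local isometry by Proposition~\ref{prop:affine}. At a centre, its link
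is a $4$-cycle in a bipartite graph. At the midpoint of $(e,n)$, the two ends have a common neighbour in $\IZ/c$
if and only if $n\equiv r\bmod c$, i.e., if and only if the corresponding square is present in $Y$. So
the map is a convex embedding. An edge of $Y$ is determined by the $\Gamma$-orbit of its image,
which is a path of length $2$ with trivial stabilizer. Call such a path a \emph{segment}. Thus, if $\widetilde Y$ and
$g\widetilde Y$ share a segment, then $g\in P$. By Lemma~\ref{lem:link}, every $4$-cycle at a centre comes
from~\eqref{eq:identity}, so its four squares lie in a sheet. Consecutive such blocks in a strip share a
segment, which proves~(iii).

(i) A geodesic of length $5$ in the intersection contains a path $m,a,m',a',m''$ with
midpoints $m,m',m''$. If it goes straight through a centre $a$ or $a'$, both sheets have the same
$4$-cycle there. If it turns at a centre, we push it across a square to a free vertex. In all cases the
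sheets share a segment.

(ii) Otherwise the bridge contains a strip of three squares with one long side in $Y_i$ and no
transverse edge in $Y_i$. This side passes either a midpoint between two free vertices or a centre
between two midpoints. In the link of that vertex, the transverse edge is a common neighbour of two
vertices belonging to $Y_i$. By the first paragraph or by Lemma~\ref{lem:link}, it belongs to $Y_i$.
\end{proof}

Write $\pi_i$ for the gate map to $Y_i$ and $d_i(A,A')$ for the diameter of $\pi_i(A\cup A')$. We also
use the sheet itself as a subscript. The intersection of a geodesic with a sheet is called an \emph{overlap}.

\begin{lemma}\label{lem:gates}
\begin{enumerate}
\item For $i\neq j$, the diameter of $\pi_i(Y_j)$ is at most $4$;
\item A vertex of a geodesic $[x,y]$ whose gate has distance at least $3$ from $\pi_i(x)$ and
$\pi_i(y)$ lies in $Y_i$. If the overlap is $[p,q]$, then $\pi_i(x)$ and $\pi_i(y)$ lie within $2$ of $p$ and $q$;
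\item If $A$ is a vertex or a sheet, $A\neq Y_j\neq Y_i$ and $d_j(A,Y_i)>14$, then $\pi_i(A)\subseteq\pi_i(Y_j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assertions (i) and (ii) follow from Lemma~\ref{lem:sheets}, because a halfspace containing a vertex of $[x,y]$ contains
$x$ or $y$. For (iii), let $x\in A$. Then $d_j(x,\pi_i(x))\ge7$, so a geodesic from $x$ to $\pi_i(x)$ meets $Y_j$.
The map $\pi_i$ is constant on this geodesic.
\end{proof}

\begin{remark}[Computing in $X$]
Edge paths are recorded by words in the underlying graph of groups, and adjacency in the links is decidable.
A path can be made geodesic by pushing across squares and deleting backtracks, and each step has finitely many
options. So we can compute intervals, fixed vertices and axes. By the proof of Lemma~\ref{lem:sheets}, we can
find the sheet, if any, containing a given geodesic of length $5$. An element $g$ with an axis
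preserves no sheet if and only if all overlaps of the axis have length at most $\|g\|+4$.
\end{remark}

\section{Filling the sheets}\label{sec:filling}

Let $\widehat Y$ be an aspherical complex obtained from $Y$ by attaching any set of $2$-cells, and write
$\bar P=P/N$ for its fundamental group. Let $N_i$ be the conjugate of $N$ belonging to $Y_i$, and let $\caln$ be the
subgroup generated by all $N_i$. Put $\bar\Gamma=\Gamma/\caln$, $\bar X=\caln\backslash X$ and
$\bar Y_i=N_i\backslash Y_i$, where we identify $\bar Y_i$ and $\bar Y_j$ if the sheets lie in one $\caln$-orbit.

\begin{definition}[Reduced geodesic]
An overlap is \emph{long} if its length is at least $100$. A geodesic is \emph{reduced} if each long overlap $[p,q]$
with a sheet $Y_i$ satisfies $d(p,nq)>90$ for all $n\in N_i$. A non-trivial element of $\bar\Gamma$ is \emph{elliptic}
if it fixes a vertex of $\bar X$, \emph{parabolic} if it is conjugate into $\bar P$, and \emph{regular} if it has a lift
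which preserves no sheet and has a reduced axis. A \emph{translation} is a conjugate of a non-trivial translation in
the group $B$ of a centre.
\end{definition}

\begin{theorem}[Filling]\label{the:filling}
\begin{enumerate}
\item Attaching the same $2$-cells to $\bfX$ gives an aspherical complex with fundamental group $\bar\Gamma$.
The group $\bar P$ and the vertex stabilizers of $\Gamma$ inject into $\bar\Gamma$, and $\bar P$ is malnormal;
\item Each non-trivial element is exactly one of elliptic, parabolic and regular, and its non-trivial powers have the same type;
\item The commensurator of a translation is its group $B$. The commensurator of any other elliptic element, and
of any regular element, is infinite cyclic.
\end{enumerate}
\end{theorem}

The proof occupies this section. The lemmas on the way will be used again in Section~\ref{sec:self}.

\subsection{Shortening and asphericity}

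For $g\in\caln$ let $|g|$ be the least number of factors from $\bigcup N_i$ with product $g$.

\begin{lemma}\label{lem:shortening}
For $1\neq g\in\caln$ and every vertex $x$, there are a sheet $Y_i$ and $n\in N_i$ with $d_i(x,gx)\ge1000$ and
$|ng|<|g|$. Consequently $\caln$ acts freely on $X$, and $gY_i\cap Y_i\neq\emptyset$ implies $g\in N_i$.
\end{lemma}
\begin{proof}
The last assertion follows by iterating the first with $x,gx\in Y_i$, using Lemma~\ref{lem:gates}~(i). We use induction on
$k=|g|$, so it is available for elements with fewer factors.

A shortest factorization defines a homomorphism $\pi_1(\Sigma)\to\Gamma$, where $\Sigma$ is a disc with $k$ holes
and a base point on its outer boundary. Assign to each lift of a hole the corresponding sheet. Assign to each lift of
the based outer loop the corresponding translate of the interval $W$ from $x$ to $gx$. There is an equivariant map
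$\widetilde\Sigma\to X$ which sends these lifts to edge paths in the assigned subcomplexes, and the base point to $x$.
Make it transverse to the hyperplanes. We get a system of curves on $\Sigma$, whose crossings correspond to squares
and whose endpoints correspond to edges. Minimize over all choices, in this order, the numbers of crossings, endpoints and
closed curves. The usual local homotopies show that two crossings joined by an arc do not form a mirror pair.
They also show that the square of a crossing joined by an arc to the boundary is not in the assigned subcomplex.

For a complementary region $\Omega$, let $a$ be the number of its corners at crossings and $b$ the number of its
segments on $\partial\Sigma$ between consecutive endpoints. The numbers $4\chi(\Omega)-a-2b$ add up to
$4\chi(\Sigma)=4-4k$. Suppose that $\Omega$ is a disc without the base point. Then $b=0$ implies $a\ge4$ by
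the link condition, and $b=1$ implies $a\ge2$ by convexity. Call such a disc \emph{flat} if $(a,b)$ is $(2,1)$ or $(0,2)$.
Flat regions contribute $0$, the region of the base point at most $5/2-b/2$, and all others at most $-b/2$. So fewer than
$8k$ boundary segments lie in regions which are not flat. Each hole has at least $10^4$ endpoints. Hence some hole,
with sheet $Y_i$, has $1000$ consecutive endpoints with only flat regions between them.

These regions all have the same type. Type $(2,1)$ would give a strip along $Y_i$ which contradicts
Lemma~\ref{lem:sheets}~(ii). So they form a band of parallel arcs to another part of the boundary, with
assigned subcomplex $W'$. The band maps to a path in $Y_i\cap W'$, which is geodesic by minimality.
If $W'$ is a sheet, it is therefore $Y_i$. A band between different holes would then allow us to merge them and lower $k$.
A band from the hole to itself cuts off a disc with fewer than $k$ holes, whose boundary element preserves $Y_i$
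and hence lies in $N_i$. Adding this disc and the band to the hole contradicts minimality.
So the band ends on the outer boundary, and we may take $W'=W$. Then $d_i(x,gx)\ge1000$, and cutting
along the band expresses some $ng$, $n\in N_i$, by $k-1$ factors.
\end{proof}

\begin{lemma}\label{lem:aspherical}
The complex in Theorem~\ref{the:filling}~(i) is aspherical.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:shortening}, $\bar X$ is a non-positively curved square complex in which the $\bar Y_i$ embed.
The universal covering in question is homotopy equivalent to the space $X^*$ obtained from $\bar X$ by coning off
the $\bar Y_i$. Each $\bar Y_i$ is a subcomplex of the contractible $2$-complex covering $\widehat Y$, so $H_2(\bar Y_i)=0$ and
$H_3(X^*)=0$. It remains to prove $\pi_2(X^*)=0$.

An essential sphere gives a map to $\bar X$ of a sphere with $k$ holes, the holes going to the $\bar Y_i$. Minimize $k$, and
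then minimize as above. We have $k\ge1$ since $\bar X$ is aspherical, and each hole is essential in its $\bar Y_i$.
The same count, now with sum $8-4k$, gives a band whose two ends have the same sheet. Either two holes can be merged,
or the sphere splits into two smaller ones, one of which is essential. Both are impossible.
\end{proof}

\subsection{Chains and projections}

A \emph{chain} is a sequence $O_0,\ldots,O_m$ in which the ends are vertices or sheets, the inner terms are sheets,
consecutive terms differ, and
\begin{itemize}
\item $d_j(O_a,O_{a+1})\le120$ for every sheet $Y_j\neq O_a,O_{a+1}$;
\item $d_i(O_{a-1},nO_{a+1})>80$ if $O_a=Y_i$ is an inner term and $n\in N_i$.
\end{itemize}
\emph{Bending} at $O_a=Y_i$ means applying some $n\in N_i$ to all later terms. The result is again a chain.

By Lemma~\ref{lem:gates}, the endpoints of a reduced geodesic and the sheets of its long overlaps form a chain. If the
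geodesic ends at the gate of its first vertex in a sheet, this sheet can serve as the last term. A non-reduced geodesic
can be shortened by moving its endpoint by an element of some $N_i$. So a vertex is joined by a chain to some
$\caln$-translate of any given vertex or sheet. If $g$ preserves no sheet and has a reduced axis, we choose a vertex $x$ on it, at
the start of a long overlap if there is one. Then $x$ and $g^ix$ are joined by the chain of the long overlaps starting in $[x,g^ix)$.

\begin{lemma}\label{lem:chains}
\begin{enumerate}
\item If $a<b$ and $O_b$ is a sheet, then $\pi_{O_b}(O_a)\subseteq\pi_{O_b}(O_{b-1})$. Hence the inner terms $O$ are
distinct and satisfy $d_O(O_0,O_m)>72$;
\item If $Y_j$ is not a term, then $\pi_j(O_0)\subseteq\pi_j(O_a)$ and $\pi_j(O_m)\subseteq\pi_j(O_{a+1})$ for some $a$;
\item A concatenation of at most four chains from a vertex $x$ to $gx$, $g\in\caln$, can be bent at its sheets into a closed one.
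\end{enumerate}
\end{lemma}
\begin{proof}
(i) By induction $d_{O_{b-1}}(O_a,O_b)>76$ for $a<b-1$. Apply Lemma~\ref{lem:gates}~(iii).

(ii) For inner $O_a$, one of $d_{O_a}(O_0,Y_j)$ and $d_{O_a}(O_m,Y_j)$ exceeds $14$. So each $\pi_j(O_a)$ contains
$\pi_j(O_0)$ or $\pi_j(O_m)$. The first alternative holds for $a=0$ and the second for $a=m$.

(iii) If $g\ne1$, the sheet given by Lemma~\ref{lem:shortening} is a term, by (ii) and $4\cdot120<1000$. Bending there lowers $|g|$.
\end{proof}

Fix a sheet $Y_0$. For a vertex $\bar x$, choose a chain $O_0,\ldots,O_m$ from a lift of $\bar x$ to $Y_0$, and let
$\bar\pi(\bar x)\in\bar Y_0$ be the image of a vertex of $\pi_0(O_{m-1})$. Bending moves each pair of consecutive
terms by an element of $\caln$. So Lemma~\ref{lem:chains}~(i) and~(iii), applied to two chains, show that
different choices are at distance at most $8$ in $\bar Y_0$. For $\bar x\in\bar Y_0$ we take $\bar\pi(\bar x)=\bar x$.

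\begin{lemma}\label{lem:projection}
\begin{enumerate}
\item If a reduced geodesic from $x$ to $y$ has a long overlap $[p,q]$ with $Y_0$, then $\bar\pi(\bar x)$ and $\bar\pi(\bar y)$
lie within $20$ of $\bar p$ and $\bar q$;
\item The projections of an edge and of any $\bar Y_j\neq\bar Y_0$ have diameter at most $200$;
\item If $g\in\Gamma$ fixes a vertex, or preserves no sheet and has a reduced axis, then the projections of the sets
$h\langle g\rangle\bar o$, $h\in\bar\Gamma$, have diameters bounded by a number computable from $g$ alone.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), cut the chain of the geodesic at $Y_0$. Next suppose that $x$ and $y$ are joined by a chain, or by two chains
$x,Y_j$ and $Y_j,y$ with $x,y\in Y_j$, and that no term lies over $\bar Y_0$. Add the chains to $Y_0$ and close the polygon by bending.
Its corners $x,y$ then satisfy $d_0(x,y)\le120$, so the projections are at distance at most $200$. This proves~(ii) and
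the first case of~(iii). In the second case, a term over $\bar Y_0$ contributes at most $\|g\|+50$, as in~(i).
\end{proof}

\subsection{Commensurators}

\begin{lemma}\label{lem:elliptic}
From a reduced geodesic $[x,y]$ one can compute a finite set $E(x,y)$ of geodesics starting at $x$ with the following
properties. Each has length $3$ or ends at $y$. If $[x,y']$ is also reduced and $g\in\Gamma_x$ maps $\bar y'$ to $\bar y$,
then $gE(x,y')$ meets $E(x,y)$.
\end{lemma}
\begin{proof}
If there is no long overlap, take the initial parts of length $\min\{3,d(x,y)\}$ of all geodesics from $x$ to $y$. Otherwise let
$O_1$ be the first sheet of the chain. Every geodesic from $x$ to the end of a bent version of the chain contains a vertex
of $O_1$ at distance $3$ from the gate of $x$, by Lemmas~\ref{lem:chains}~(i) and~\ref{lem:gates}~(ii). There are finitely many
such vertices, and we take the initial parts of the geodesics to them. By Lemma~\ref{lem:chains}~(iii), the chains of
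$[x,y]$ and $g[x,y']$ can be bent so as to have the same end.
\end{proof}

\begin{lemma}\label{lem:regular}
Let $g,g'\in\Gamma$ preserve no sheet and have reduced axes. Then $d(\bar o,g^i\bar o)\ge|i|/c-c$ for a computable $c$.
Moreover, one can compute a finite set $\calc\subseteq\Gamma$, and for given $h,h'\in\Gamma$ a number $i_0$, such that the
following holds in $\bar\Gamma$. If $g^ih=h'g'^j$ with $|i|,|j|\ge i_0$, then $h'\in\langle g\rangle\calc\langle g'\rangle$, and
$g^a\in h'\langle g'\rangle h'^{-1}$ for some $0<a<i_0$.
\end{lemma}
\begin{proof}
A \emph{marker} is a free vertex or a geodesic midpoint--centre--midpoint. The group $\Gamma$ acts freely on markers, and we can
find the element, if any, which maps one marker to another. We will compute finite sets $M,M'$ of markers such that,
modulo $\caln$, the sets $\langle g\rangle M$ and $h'\langle g'\rangle M'$ have more than $|M||M'|$ coincidences
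$g^am=h'g'^bm'$, with different pairs $(a,m)$ and with $a$ in an interval of computable length. One coincidence gives
the assertion about $\calc=\{\gamma\mid\gamma M'\cap M\neq\emptyset\}$, and two with the same $(m,m')$ give the last assertion.

The equation gives a quadrilateral modulo $\caln$. Two sides are chains along the axis $A$ of $g$ and the
$h'$-translate $A'$ of the axis of $g'$. The other two are chains of reduced geodesics, of length at most a computable $D$.
Bend it into a closed quadrilateral, whose long sides go from $x$ to $y$ and from $x'$ to $y'$.

\emph{Case 1: One axis has a long overlap.} Say it is $A$; the other case is symmetric. For a short side, a sheet on which the
gates of the ends are more than $20$ apart comes from an overlap of length at least $5$, by Lemma~\ref{lem:chains}~(ii).
So there are at most $2D$ such sheets. The side along $A$ has at least $|i|$ inner terms. All but $4D$ of these
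terms $O$ satisfy $d_O(x,x'),d_O(y,y')\le20$, and hence $d_O(x',y')>32$. By Lemma~\ref{lem:chains}, $O$ then has, modulo $\caln$, an
overlap of length at least $5$ with $A'$, and $\pi_O(x')$ is within $110$ of an end of that overlap. Likewise $\pi_O(x)$ is within $6$ of an end of its
overlap with $A$. So for each overlap of length at least $5$ in one period of the respective axis, we put into $M$ or $M'$ the free
vertices of its sheet within $200$ of its ends.

\emph{Case 2: Neither axis has a long overlap.} Then at most $104$ hyperplanes crossing $A$ cross any given sheet.
Let $W$ be the convex hull of $A$. In the product of the two trees, $A$ is a straight line or a periodic staircase.
Thus each vertex of $W$ outside $A$ is a corner of the rectangle spanned by two vertices of $A$. These are less than $1000$
periods apart. Otherwise, taking medians would give a flat square of side $200$ in $W$, contrary to
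Lemma~\ref{lem:sheets}~(iii). So $W$ is finite modulo $\langle g\rangle$ and computable. Let $M$ represent the markers in $W$,
together with the free vertices of all pairs of adjacent squares at a centre whose two outer edges at that centre lie in $W$.
It is finite by Lemma~\ref{lem:link}. Define $M'$ likewise, and let $W'$ be the convex hull of the translate of $A'$ in the closed quadrilateral.

A short side is traced by at most $D$ edges and $D$ paths inside sheets. So all but $210D$ of the hyperplanes between $x$ and $y$
cross $W'$, and the bridge between $W$ and $W'$ contains a strip of length at least $|i|-210D$. If its width is $0$,
each subpath of length $3$ contains a common marker. Otherwise Lemma~\ref{lem:sheets}~(iii) shows that the width is at most $2$
and that both sides are equal or adjacent to one line through free vertices. The inner free vertices of that line are common markers.

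Finally, replace the quadrilateral by a bigon with one short side of length $D$. The same counts give $|i|\le2D$ in
Case~1 and $|i|\le105D$ in Case~2. This proves the first assertion. It also converts a bound on $b$ in
$g^a=h'g'^bh'^{-1}$ into a bound on $a$, as needed for the symmetry in Case~1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:filling}]
Lemmas~\ref{lem:shortening} and~\ref{lem:aspherical} give (i) except for malnormality. In particular, $\bar\Gamma$ is torsionfree.
A non-trivial element of $\bar P$ has unbounded orbits in the corresponding $\bar Y_0$, since the action is free and $\bar Y_0$ is locally finite.
By Lemma~\ref{lem:projection}, it preserves no other $\bar Y_j$ and is neither elliptic nor regular.
Regular elements are not elliptic by Lemma~\ref{lem:regular}.

Given an element which is neither elliptic nor parabolic, choose a lift $g$ with $\|g\|$ minimal. Suppose that an axis has a long
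overlap $[p,q]$, oriented in the direction of $g$, with $d(p,nq)\le90$. Then $d(p,ngp)\le90+d(q,gp)$. Since
$100\le d(p,q)\le\|g\|+4$, this is less than $\|g\|$. So the axis is reduced, and (ii) follows.

By Lemma~\ref{lem:regular} with $g=g'$ and $h=h'$, the commensurator of a regular element $g$ consists of finitely many double cosets
of $\langle g\rangle$. Each is a finite union of cosets, so the commensurator is virtually cyclic, hence cyclic.
If $1\neq g\in\Gamma_x$ fixes $\bar y$, then by Lemma~\ref{lem:elliptic} a non-trivial power of $g$ fixes a member of $E(x,y)$. This member has length
less than $3$, so the power fixes $y$. Hence the vertices of $\bar X$ fixed by non-trivial powers of $g$ include exactly one midpoint,
or consist of one centre. The commensurator fixes this vertex, and so it can be computed in $\IZ$ or $B$. In $B$ it is the
whole group for a translation, and the cyclic stabilizer of a rational number otherwise.
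\end{proof}

\section{A group containing a copy of itself}\label{sec:self}

Attach the discs of $Y^+$ to $\bfX$ and collapse a maximal tree. This gives a finite presentation $\langle S\mid R\rangle$.
Let $F$ be the free group on $S$. Distinguish one copy of $T$ in $\bfT$, and let $\lambda_m\in F$ be the word of a loop in $Y$
representing its petal $a_m$. The relators printed by our program will depend on $S$ and the $\lambda_m$. This is legitimate
by Kleene's recursion theorem~\cite[Chapter~11]{Rogers}, which allows a program to use its own code.

\subsection{Lists and levels}

Reserve a petal $\bar s=a_{m(s)}$ for each $s\in S$, and write $\bar w$ for the copy of a word $w\in F$ in these petals. Define
$\phi\colon F\to F$ by $\phi(s)=\lambda_{m(s)}$, and put
$$H_j=\langle S\mid\phi^i(R),\ 0\le i<j\rangle\quad(0\le j\le\infty),\qquad V=H_\infty.$$
Thus $H_0=F$, and $\phi$ induces maps $H_{j-1}\to H_j$. We refer to $j$ as the \emph{level}.

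The program will produce a \emph{list} of \emph{entries}, numbered $0,1,2,\ldots$ Each entry owns finitely many petals, and no petal is used twice.
\begin{itemize}
\item An entry $n$ of \emph{kind A} is a word $v_n\in F$. Entry $0$ is of this kind, and $v_0$ represents some $\gamma_e$.
For $n\ge1$, the entry owns a petal $y_n$ and prints the relation $y_n^{-1}\bar v_0y_n=\bar v_n$.
\item An entry of \emph{kind B} is a pair $(k,u)$ with $k\ge1$ and $u\in F$. It owns petals $a_{m_i}$, $i\in\IZ/k$.
Put $x_i=\lambda_{m_i}$, $u_{k-1}=u^{-1}$, and $u_i=1$ otherwise. The entry prints the relations $a_{m_i}=\overline{x_{i+1}u_i}$.
\end{itemize}
For kind B we get $x_i=\phi(x_{i+1}u_i)$ in $H_1$. With $\eta_i=\phi^{k-i}(u)$ for $0\le i<k$, iteration gives
\begin{equation}\label{eq:quine}
\phi^k(x_i)=x_i\eta_i\quad\text{in }H_k.
\end{equation}

Call level $0$ \emph{sound} if the $\langle v_n\rangle$ form a malnormal family of infinite cyclic subgroups of $F$.
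Soundness of a higher level is defined below. It will imply the same malnormality, and that the presentation is aspherical.

Suppose that $j\ge1$ and all lower levels are sound, and put $H=H_{j-1}$. Attach the relators of $H$, written in the petals $\bar s$, to the distinguished copy of $T$.
The result is aspherical. Its group $L(H)$ is a multiple HNN-extension of $H$, whose stable letters are the $y_n$ and the unused petals.
Attaching the corresponding discs to $Y^+$ gives an aspherical complex $\widehat Y$. Its group $\bar P$ is the free product of $L(H)$,
copies of $L(F)$ and a free group. Theorem~\ref{the:filling} applies with $\bar\Gamma=H_j$. So the presentation of $H_j$ is aspherical, and
$\phi$ is the inclusion
$$H\subseteq L(H)\subseteq\bar P\subseteq H_j.$$
Through $\mu$, the group $\bar P$ acts on a tree-like union of \emph{pieces} glued at vertices. The pieces are the
universal coverings of the components of $\bfT$, with the new discs included. It also acts on a Bass-Serre tree $\calt$, for the splitting whose vertex groups
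are $H$ and the copies of $F$, and whose edge groups are trivial or generated by copies of the $v_n$.

\begin{lemma}\label{lem:tree}
\begin{enumerate}
\item Geodesics of length $3$ in $\calt$ have trivial stabilizers. A parabolic element which is not conjugate into $\phi(H)$ has an infinite cyclic commensurator;
\item For $1\neq h\in H$, the commensurator of $\phi(h)$ in $H_j$ is the image of that of $h$. If $\phi(h)$ and $\phi(h')$ are conjugate in $H_j$, then
$h$ and $h'$ are conjugate in $H$, or both are conjugate to powers of words $v_n$;
\item Suppose that a product of given elements of $\bar P$ and of powers of given elements hyperbolic on $\calt$ fixes the base vertex. Then the
exponents can be lowered below a computable bound without changing the product.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\bar P$ is malnormal, we can work in $\bar P$. Every non-trivial edge group joins a conjugate of $v_0$ to a conjugate of some $v_n$ with $n\ge1$.
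By malnormality, the fixed tree of a non-trivial element of a vertex group is a vertex or a star, with $v_0$ at its centre, and it is shared by all non-trivial powers.
The commensurator fixes this vertex or centre. The commensurator of a hyperbolic element acts faithfully on its axis and is torsionfree. This gives (i) and (ii).

In (iii), the product traces a closed path made of boundedly many edges and segments of axes. Each edge is crossed equally often in both directions.
So if one exponent is large, two factors $v^k$ and $v'^{k'}$, say with $k,k'>0$ and with the subword $z$ between them, run through a long common segment in opposite
directions. Let $a$ and $a'$ be the translation lengths of $v$ and $v'$. Then $v^{a'}zv'^{a}z^{-1}$ fixes a geodesic of length $3$ and is trivial.
Hence we can replace $(k,k')$ by $(k-a',k'-a)$.
\end{proof}

\begin{definition}[Admissible entries of kind A]\label{def:admissible}
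A word $v$ is \emph{in shape} at level $j$ if it is non-trivial in $H_j$ and its image in $\Gamma$ is given in one of the following ways:
\begin{itemize}
\item[(e)] It fixes a vertex of $X$ and is not a translation;
\item[(r)] It preserves no sheet, and a specified axis is reduced;
\item[(p)] It lies in $P$ and is spelled by a specified word in the edges of $\bfT$. This word is a cyclically Britton-reduced word in the petals
of $L(H)$ containing a stable letter, or it is a loop in another copy of $T$, or its periodic path splits into finite maximal subpaths in single pieces, none of them closed.
\end{itemize}
The specified data are part of an entry. Entry $n$ is \emph{admissible} at level $j$ if $v_n$ is in shape, is not a proper power in $H_j$, and is not conjugate in $H_j$ to
$v_m^{\pm1}$ for $m<n$. Level $j$ is \emph{sound} if all entries of kind A are admissible.
\end{definition}

By Theorem~\ref{the:filling} and Lemma~\ref{lem:tree}, the elements in shape are, up to conjugacy, exactly those which are neither translations nor conjugate into
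$\phi(H)$. This class is closed under non-trivial powers and roots, and its members have cyclic commensurators. So at a sound level the $\langle v_n\rangle$ form a malnormal family, as claimed.

Admissibility says that certain equations fail. Hence it passes from level $j$ to the levels $1,\ldots,j$, and from all finite levels to level $\infty$.
If all finite levels are sound, everything above holds for $j=\infty$, with $H=V$.

\subsection{Decision problems}

The following algorithms may ask how a given petal is used in the list, and which words $v_n$ have at most a given cyclically reduced length.
They use no other information about the list, apart from finitely many entries in their input.

\begin{lemma}\label{lem:algorithms}
Suppose that all levels below $j\ge1$ are sound.
\begin{enumerate}
\item Given an oracle for the word problem of $H_j$, words $v,v'$ in shape and words $h,h'$, one can decide whether $h=v^i$ has a solution, and whether $v^ih=h'v'^{i'}$ has one;
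\item Given this oracle, one can decide whether an entry of kind A is admissible, provided that the earlier ones are;
\item The word problem of $H_j$ is solvable, uniformly for finite $j$.
\end{enumerate}
The algorithms in (i) and (ii) are the same for all $3\le j\le\infty$.
\end{lemma}
\begin{proof}
The oracle solves the word problems of $\bar P$ and, through $\phi$, of all lower levels. At level $0$ we use the standard algorithms for free groups.
Whether $d(p,nq)\le90$ for some $n\in N_i$ is decided by testing finitely many loops in $Y$. So the word problem of $\bar P$ suffices to recognize and compute reduced geodesics.
By Lemma~\ref{lem:projection}~(ii), an element $h\in\bar P$ is represented by a based loop in $Y$ of length bounded in terms of the length of $h$. So we can decide membership in $\bar P$ and find such a loop.

(i) Consider $h=v^i$. In case (r), Lemma~\ref{lem:regular} bounds $i$. In case (e), with fixed vertex $x$, compute a reduced geodesic from $x$ to a lift of $h\bar x$.
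By Lemma~\ref{lem:chains}, it is constant if and only if $h$ fixes $\bar x$, and then the problem lies in $\IZ$ or $B$. In case (p), we may assume $h\in\bar P$. If $v$ is hyperbolic on $\calt$,
then $i$ is bounded. Otherwise we find the only possible $i$ by retracting to the relevant factor $L(F)$ and using Britton's lemma there. In particular, we can solve this problem
in $H$, so we can compute geodesics in $\calt$.

For the second equation it now suffices to reduce one exponent to finitely many values.

If $v$ and $v'$ are regular, Lemma~\ref{lem:regular} lets us lower $|i|$ until $|i|<i_0$ or $|i'|<i_0$. If $v$ is regular and $v'$ is elliptic, its first assertion bounds $i$.

If both are elliptic, let them fix $x$ and $x'$, chosen to be midpoints when possible. Then $v^i$ maps $h\bar x'$ to $h'\bar x'$, so by Lemma~\ref{lem:elliptic} it maps one of
finitely many paths at $x$ to one of finitely many others. Each such condition determines $i$ by a computation in the links, unless the path is constant or is a single edge from a midpoint to a centre.
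In the first case the problem lies in one vertex group, and in the second we exchange the roles of $v$ and $v'$.

If $v\in\bar P$ but not both of $v',h'$ lie in $\bar P$, then Lemma~\ref{lem:projection} bounds the length of a loop in $Y$ representing $v^i=h'v'^{i'}h^{-1}$.

It remains to treat $v,v',h,h'\in\bar P$. If both $v$ and $v'$ are hyperbolic on $\calt$, use Lemma~\ref{lem:tree}~(iii). If just one is, its exponent is bounded by distances in $\calt$.
If they fix vertices $q,q'$, then $v^i$ maps $[q,hq']$ to $[q,h'q']$. At the first edge not fixed by $v$, or at $hq'$ if there is none, this is a double coset problem in a free vertex group.

(ii) Being in shape is decidable by the above. Words of different types are not conjugate. For type (e), roots and conjugacy are read off in $\IZ$ or $B$,
by the end of the proof of Theorem~\ref{the:filling}. For type (r), Lemma~\ref{lem:regular} shows that conjugate elements are conjugate by a member of $\calc$. It also shows that $v$ is
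not a proper power if and only if each member of $\calc$ commuting with $v$ is a power of $v$.

For type (p) we work in $\bar P$. Two elements of a vertex group $F$ are conjugate if and only if they are conjugate in $F$, or are conjugate there to $v_m^k$ and $v_n^k$ for some $m,n,k$.
Their roots lie in $F$. For hyperbolic elements, a conjugator or root can be assumed to map a fixed subpath of length $3$ of one axis to one of finitely many subpaths of the other.
At most one element does this, and it can be computed. Indeed, matching the first edges confines it to a coset of an edge group, and the first edge not fixed by that group gives
an equation as in (i) in $H$ or $F$, with at most one solution.

(iii) By induction and (i), membership in the edge groups is decidable in $H$. So Britton's lemma solves the word problem of $\bar P$. A word $w$ is trivial in $H_j$ if and only if a
reduced geodesic from $o$ to a lift of $w\bar o$ is constant.
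\end{proof}

\subsection{Passing to the previous level}

From now on, words may contain three sorts of \emph{letters}: the elements of $S^{\pm1}$, arbitrary powers $v_n^k$, and the elements $x_i^{\pm1}$ of entries of kind B. The last
are called \emph{B-letters}. Each letter stands for an element of $F$. We \emph{mark} the position before each letter $x_i$ and after each letter $x_i^{-1}$.

\begin{lemma}[Descent]\label{lem:descent}
There are a computable number $C\ge1$ and, for each entry $n$, a number $c_n\ge C$, computable before the petals of the entry are chosen, with the following property. Let all levels
below $j$ be sound, and let $w$ be a cyclic word whose letters of kind A belong to entries admissible at level $j$.
\begin{itemize}
\item[(a)] Suppose that $w$ is conjugate in $H_j$ to $\phi(h)$, where $h\in H_{j-1}$ is not conjugate to a power of any $v_n$. Then $w$ has a descendant conjugate to $h$.
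\item[(b)] Suppose that $w$ is trivial in $H_j$ but not in $H_{j'}$, where $1\le j'\le j$. Then $w$ has a descendant which is trivial in $H_{j-1}$ but not in $H_{j'-1}$.
\end{itemize}
Here a \emph{descendant} is a cyclic word $w'$ built as follows.
\begin{itemize}
\item Some B-letters $x_i^{\pm1}$ of $w$ \emph{survive}. They contribute $(x_{i+1}u_i)^{\pm1}$, in the same cyclic order. If $\xi$ is the subword of $w$ from the mark of one survivor to
that of another, or once around to the same mark, and $\xi'$ is the corresponding subword of $w'$, then $\xi=\phi(\xi')$ in $H_j$.
\item The other letters come from a collection of petals. Their total length is at most the sum over the letters of $w$ of $C$ for a letter in $S^{\pm1}$ and $c_n$ for a letter of entry $n$.
A petal $\bar s$ contributes $s^{\pm1}$, a petal $y_n$ at most one letter $v_0^k$ or $v_n^k$, a petal $a_{m_i}$ the word $(x_{i+1}u_i)^{\pm1}$, and an unused petal nothing.
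\end{itemize}
\end{lemma}
\begin{proof}
We project successively to a sheet, a piece and a vertex group.

\emph{Step 1.} In case (a), let $\bar Y_0$ be the translate preserved by $w$. In case (b), work at level $j'$ and take a reduced geodesic from $o$ to a lift of $w\bar o$. It is not constant.
Its ends are identified at level $j$, so by Lemma~\ref{lem:chains} it is not reduced there. Thus it has a long overlap $[p,q]$ with a sheet $Y_0$, such that $d(p,nq)\le90$ for an element $n$ which
lies in $N_0$ at level $j$ but not at level $j'$.

In both cases, project the images of $\bar o$ under the prefixes of $w$ to $\bar Y_0$. A letter in $P$ which is read inside $\bar Y_0$ is \emph{kept}; this concerns B-letters and letters of type (p).
By Lemma~\ref{lem:projection}, every other letter can be replaced by a path in $\bar Y_0$ whose length is bounded in terms of its entry. In case (a), take the last projection to be the $w$-translate of
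the first. We get a loop in $Y$ conjugate to $w$. In case (b), Lemma~\ref{lem:projection}~(i) lets us close the path in $Y$ with at most $130$ edges, so that the loop represents a conjugate of $n^{\pm1}$
at level $j'$. Apply $\mu$, using the specified spellings for the kept letters, and $a_{m_i}$ for $x_i$.

\emph{Step 2.} Lift the loop to the tree of pieces at level $j$. In case (a), it preserves a piece over the distinguished copy of $T$. Delete the edges outside this piece, which form closed subpaths.
In case (b), the lift is closed, so it can be removed by successively deleting closed maximal subpaths in single pieces. One of these is non-trivial at level $j'$, and we retain it. It lies over the
distinguished copy, since the others do not depend on the level. In either case a kept letter in $L(H)$ is retained or deleted as a whole. Any other kept letter contributes at most one period of its spelling,
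since it is in shape. Convert everything except the retained letters of $L(H)$ into petals by~\eqref{eq:petals}.

\emph{Step 3.} Replace each petal $a_{m_i}$ by $\overline{x_{i+1}u_i}$, and follow the word in the Bass-Serre tree of $L(H)$. In case (a), it fixes a unique vertex, which the path therefore visits.
Retain the letters read at this vertex. Replace each excursion from it by the element of the edge group which it represents, and attribute that element to the stable letter starting the excursion.
In case (b), reduce the word by Britton's lemma. Each pinch, and the final step, uses one relation of $H_{j-1}$. It is a cyclic word consisting of letters read at one vertex and of edge group elements, which replace the
omitted subwords and can be attributed to distinct adjacent stable letters. One of these relations fails in $H_{j'-1}$, and we retain it. In both cases a kept power $v_n^k$ follows a geodesic,
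so that at most two periods of its petals contribute. Removing the bars gives $w'$.

The survivors are the kept B-letters retained throughout. Between them we have only replaced subwords by words equal to them in $H_j$. For the subword passing the closing part in case (b), this holds because all
the cyclic words are trivial in $H_j$. The bounds on lengths are computable and independent of the level, and they define $C$ and $c_n$.
\end{proof}

\begin{lemma}\label{lem:finite}
From a number $\beta$ and the entries before $n$, one can compute a finite set $\calz\subseteq F$ with the following property. Let the levels below $j$ be sound and these entries, if of kind A,
admissible at level $j$. If a word of at most $\beta$ letters from $S^{\pm1}$ and these entries represents an element of $\phi(H_{j-1})$, then it is equal in $H_j$ to a member of $\calz$.
\end{lemma}
\begin{proof}
Perform Steps 1 and 2 with base points, for the sheet $\widetilde Y$ and the piece of $L(H)$. We get a product of petals of bounded total length, B-letters of earlier entries, and at most $\beta$ powers of words $v_m$, $m<n$, hyperbolic on $\calt$.
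Bound the exponents by Lemma~\ref{lem:tree}~(iii), and replace each petal $a_m$ by $\lambda_m$.
\end{proof}

\subsection{The contraction estimate}

We give each entry $n$ a \emph{cost} $\kappa_n$ and a \emph{price} $\omega_n$. Its letters have the same cost and price, and letters in $S^{\pm1}$ have cost and price $1$. Let $\ell_n$ be the length
of $u$ for an entry $(k,u)$, and $0$ for kind A. Put
$$\kappa_n=c_n+100\ell_n+32\sum_{m<n}\kappa_m,\qquad\beta_n=2^{n+5}\kappa_n.$$

\begin{definition}[Admissible entries of kind B]
For an entry $n$ of kind B, let $\calz_n$ be the set given by Lemma~\ref{lem:finite} for $\beta_n$. The \emph{test words} are
$$z^{-1}\eta_i\phi^k(z)\quad\text{and}\quad z^{-1}\eta_i\phi^k(z)\eta_{i'}^{-1}\qquad(z\in\calz_n,\ 0\le i,i'<k,\ i'\neq i).$$
The entry is \emph{admissible} at level $j$ if no test word is trivial in $H_j$. Let $\tau_n\ge1$ be at least twice the length of every test word and every member of $\calz_n$.
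\end{definition}

For $k=1$ there are only test words of the first form. We require that the $\omega_n$ increase, that $\omega_n\ge\kappa_n$, and that
\begin{equation}\label{eq:price}
\omega_n\ge6(k+\tau_n)\kappa_n\quad\text{for kind B}.
\end{equation}
We also require that the petals $\bar s$ have length at least $100C$, and that those of entry $n$ have length at least $100C(\omega_n+\ell_n)$. Then a petal $a_m$ contributes letters of total price at most $m/(100C)$
to a descendant. Call all letters of a descendant \emph{new} except the successors $x_{i+1}^{\pm1}$ of the survivors. We obtain
\begin{equation}\label{eq:contraction}
\text{total price of the new letters of }w'\ \le\ \cost(w)/8.
\end{equation}

\begin{proposition}\label{prop:depth}
Let $w\in F$ have length $\ell$, and let $2\ell\le d\le j<\infty$. Suppose that all levels below $j$ are sound, and that all entries with $\omega_n\le\ell$ are admissible at level $j$.
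\begin{itemize}
\item[(a)] If $w$ is conjugate in $H_j$ into $\phi^d(H_{j-d})$, then $w=1$ in $H_j$.
\item[(b)] If $w=1$ in $H_j$, then $w=1$ in $H_d$.
\end{itemize}
\end{proposition}
\begin{proof}
We use induction on $\ell$, for all $j$ at once. Suppose that (a) or (b) fails. We construct cyclic words $w_0=w,w_1,\ldots,w_{d-1}$ by Lemma~\ref{lem:descent}, and refer to the index $r$ as time.
In case (a), $w_r$ is non-trivial in $H_{j-r}$ and conjugate into $\phi^{d-r}(H_{j-d})$. The lemma applies for $r\le d-2$, since at a sound positive level no non-trivial power of a $v_n$ is conjugate into the image of $\phi$.
In case (b), $w_r$ is trivial in $H_{j-r}$ but not in $H_{d-r}$.

After each step we remove all cyclic subwords $x_izx_i^{-1}$ with $z=1$ in $H_{j-r}$, as follows. In case (a), and in case (b) if $z=1$ in $H_{d-r}$, delete the subword. Otherwise replace $w_r$ by $z$.
This only deletes letters, and it does not change the values in $H_{j-r}$ of the subwords between the remaining marks.

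Suppose that $w_0,\ldots,w_s$ have been constructed and involve only entries with $\omega_n\le\ell$. We will show
\begin{equation}\label{eq:total}
\Theta:=\sum_{r=0}^s\cost(w_r)\le4\ell/3.
\end{equation}
By~\eqref{eq:contraction}, the next word then also involves only such entries, so the construction continues. As all $w_r$ are non-empty, we reach the contradiction $d\le4\ell/3$.

A \emph{strand} is a new B-letter together with its successors at later times. Consider two letters of an entry $n$ of kind B which are cyclically consecutive among the letters of that entry in $w_r$. They may coincide.
Call the pair \emph{close} if the first has exponent $1$ or the second has exponent $-1$, and if the word $z$ between them has at most $\beta_n$ letters, all from $S^{\pm1}$ or earlier entries.

\emph{Claim: An ordered pair of strands is close at no more than $k+\tau_n$ times.}

Otherwise it is close at some time $r\ge k$, and both strands are still present at time $r+\tau_n$. Up to inversion, the subword $\xi$ between the marks at time $r$ is $x_iz$ or $x_izx_{i'}^{-1}$.
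It lies in the image of $\phi^{\tau_n}$ in $H_{j-r}$. In particular, $z$ lies in the image of $\phi$, so we can replace it by a member of $\calz_n$.
If $\xi=x_izx_i^{-1}$, the induction hypothesis gives $z=1$ in $H_{j-r}$, which we have excluded. In the other cases, $\xi^{-1}\phi^k(\xi)$ lies in the image of $\phi^{\tau_n}$ in $H_{j-r+k}$.
By~\eqref{eq:quine}, it is conjugate there to a test word. This word is shorter than $\omega_n\le\ell$, so it is trivial by the induction hypothesis. Since $j-r+k\le j$, this contradicts admissibility, and the claim follows.

The birth of a strand creates at most two consecutive pairs, and its death at most one. So by the claim and~\eqref{eq:price}, the cost of the letters in close pairs, summed over all times, is at most the total
price of the strands.

Now consider a letter of entry $n$ of kind B which is not in a close pair. Look at the $\beta_n$ letters following it if its exponent is $1$, and preceding it otherwise. If one of them belongs to an entry $m\ge n$, take the nearest.
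Then $m>n$, and we charge $\kappa_n$ to that letter. If there is none, charge $\kappa_n/\beta_n$ to each of the $\beta_n$ letters. For each $n$, a letter is charged at most once from each side.
So a letter of entry $m$ receives at most $2\sum_{n<m}\kappa_n\le\kappa_m/16$ in the first way, and any letter at most $2\sum_{n\ge1}2^{-n-5}=1/16$ in the second.
Hence the B-letters outside close pairs contribute at most $\Theta/8$ to $\Theta$.

All remaining letters belong to $w_0$ or are new, and their costs are at most their prices. By~\eqref{eq:contraction}, the prices of all new letters, including those starting strands, add up to at most $\Theta/8$.
Thus $\Theta\le\ell+\Theta/8+\Theta/8$, which is~\eqref{eq:total}.
\end{proof}

\subsection{The construction of the list}

\begin{theorem}\label{the:list}
There is a program whose list has the following properties:
\begin{enumerate}
\item All levels are sound, all entries are admissible at all positive levels, and the requirements on prices and petals hold;
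\item Every element of $V$ which is neither a translation nor conjugate into $\phi(V)$ is conjugate to a power of some $v_n$;
\item Every pair $(k,u)$ is an entry, or has a test word which is trivial in $V$.
\end{enumerate}
\end{theorem}
\begin{proof}
The program computes $K$, $Y$, $S$ and $C$ from its own code, reserves the petals $\bar s$, and creates entry $0$. It then runs through all candidates for entries, i.e., all pairs $(k,u)$ and all words with
data as in Definition~\ref{def:admissible}. It tests whether the candidate would be admissible as the next entry at the levels $d=1,2,\ldots$, using Lemma~\ref{lem:algorithms}. Questions about the list are answered from the
part constructed so far. If a test fails, the candidate is rejected. If the test succeeds at a level $d\ge3$, and all words which it submitted to the word problem of $H_d$ have length at most $d/2$, the candidate is accepted.

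An accepted candidate gets a price and petals which meet our requirements and exceed all numbers handled so far. For kind A, including entry $0$, we also replace the word by one with the same image in $\Gamma$ which is cyclically
reduced, is not a proper power in $F$, and has length exceeding all numbers handled so far. This is possible since the kernel of $F\to\Gamma$ is a non-trivial normal subgroup of a non-abelian free group. Then the relators are printed.

This defines a list, possibly finite because some computation does not end. All answers given about the list are true for the final list. Level $0$ is sound by the choice of the words $v_n$.

Suppose that some entry is not admissible at some finite level. Let $j\ge1$ be the least such level, and $n$ the first such entry. We have $n\ge1$ by Theorem~\ref{the:filling}. Let $d$ be the level at which entry $n$ was accepted.
The levels below $j$ are sound, so the tests for this entry are correct at the levels up to $j$. Hence $d<j$. The words submitted at level $d$ have length at most $d/2<\omega_n$, and the entries before $n$ are admissible at level $j$.
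By Proposition~\ref{prop:depth}~(b), each of these words is trivial in $H_j$ if and only if it is trivial in $H_d$. So the test runs identically at level $j$ and succeeds, a contradiction. This proves~(i).

It follows that each test ends. A test at level $\infty$ submits finitely many words, and by Proposition~\ref{prop:depth}~(b) it runs identically at all large finite levels. So each candidate is accepted or rejected after
finitely many steps. A rejected candidate is not admissible at level $\infty$, which gives~(iii). For an element as in~(ii), a generator of its commensurator is conjugate to a word in shape which is not a proper power.
This candidate is accepted, unless it is conjugate to an earlier $v_n^{\pm1}$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Take the list of Theorem~\ref{the:list}, and define
$$G=\langle S,t\mid R,\ tst^{-1}=\phi(s)\ \text{for }s\in S\rangle.$$
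This is the ascending HNN-extension of $V$ along the injection $\phi$. Let $\epsilon\colon G\to\IZ$ be the exponent sum of $t$.

\begin{lemma}\label{lem:nonzero}
Every element with $\epsilon\neq0$ is conjugate to a power of $t$, and the commensurator of $t$ is $\langle t\rangle$.
\end{lemma}
\begin{proof}
Up to conjugacy and inversion, the element is $g=t^ku$ with $k\ge1$ and $u\in V$. We first show that $\epsilon$ is injective on its centralizer. Let $y\in\ker\epsilon$ commute with $g$.
After conjugating both by a power of $t$, we have $y\in V$. Then $y=\phi^k(uyu^{-1})$, so $y$ is conjugate in $V$ into $\phi^d(V)$ for every $d$. Proposition~\ref{prop:depth}~(a), applied at a large finite level, gives $y=1$.
An element commensurating $t$ centralizes a power of $t$, so it lies in $\langle t\rangle$.

Now use induction on $k$. If $(k,u)$ is an entry, then $x_0^{-1}t^kx_0=\eta_0t^k=g$ by~\eqref{eq:quine}. Otherwise one of its test words is trivial in $V$. Since $\eta_it^k=t^{-i}gt^i$, this means
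$$z^{-1}(t^{-i}gt^i)z=t^k\qquad\text{or}\qquad z^{-1}(t^{-i}gt^i)z=t^{-i'}gt^{i'}$$
for some $z\in V$, with $0<|i-i'|<k$ in the second case. In the first case we are done. In the second, the centralizer of $g$ contains an element whose exponent sum is not divisible by $k$.
So $g$ is a proper power, and the induction hypothesis applies to its root.
\end{proof}

For each square $\sigma$ of $K$, let $B_\sigma\subseteq V$ be the group of its centre, and let $b_\sigma\in B_\sigma$ be the translation by $4$.

\begin{lemma}\label{lem:zero}
Every element with $\epsilon=0$ is conjugate to a power of $v_0$ or of some $b_\sigma$. The commensurators of $v_0$ and $b_\sigma$ in $G$ are $\langle v_0\rangle$ and $B_\sigma$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:depth}~(a), a non-trivial such element is conjugate in $G$ to some $y\in V$ which is not conjugate in $V$ into $\phi(V)$. If $y$ is a translation, it is conjugate to a power of some $b_\sigma$.
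Otherwise it is conjugate to a power of some $v_n$ by Theorem~\ref{the:list}~(ii), and $\phi(v_n)$ is conjugate to $\phi(v_0)$.

Let $y$ be $v_0$ or $b_\sigma$, and let $g=t^{-a}ht^{a'}$ commensurate it, with $h\in V$ and $a,a'\ge0$. Then $h\phi^{a'}(y^p)h^{-1}=\phi^a(y^q)$ with $p,q\ne0$. Suppose $a\neq a'$.
No non-trivial power of a $v_n$ is conjugate into $\phi(V)$, so Lemma~\ref{lem:tree}~(ii) lets us cancel $\phi$ from both sides $\min\{a,a'\}$ times. Then a non-trivial power of the elliptic element $y$ is conjugate into
$\phi(V)$, contrary to Theorem~\ref{the:filling}~(ii). So $a=a'$. By Lemma~\ref{lem:tree}~(ii), $h$ is the image under $\phi^a$ of an element of the commensurator of $y$ in $V$. Hence $g$ lies in that commensurator,
which is $\langle v_0\rangle$ or $B_\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:main}]
Let $D$ be obtained from $\bfX$ by attaching the discs of $Y^+$, a loop $t$, and the $2$-cells $tst^{-1}=\phi(s)$. Its infinite cyclic covering associated with $\epsilon$ is an increasing union of subcomplexes, each consisting
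of finitely many consecutive copies of $\bfX$ with their discs and the cells between them. The subcomplex with $j$ copies is homotopy equivalent to the presentation complex of $H_j$, which is aspherical. So $D$ is aspherical, proving~(i).
Lemmas~\ref{lem:nonzero} and~\ref{lem:zero} give (ii) and~(iii).

They also show that representatives for the commensurability classes can be chosen among $\langle t\rangle$, $\langle v_0\rangle$ and the $\langle b_\sigma\rangle$. The first two are distinguished by $\epsilon$, and they are the
only ones with cyclic commensurators. The groups $B_\sigma$ are carried by disjoint presentation complexes in $\bfX$. Proposition~\ref{prop:criterion} now gives a finite two-dimensional model for $\edub{G}$.
Its orbit space has Euler characteristic $\chi(D)+2=|R|+2$, so it is not contractible.
\end{proof}

\end{document}
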